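# A converse to Deligne's conjecture and to its cyclic version

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $E_2$-ring is the topological Hochschild cohomology of a ring spectrum, and that every coconnective $E_2$-ring is that of an ordinary ring. In particular, every non-negatively graded Gerstenhaber algebra over $\mathbb Q$ is the Hochschild cohomology of an associative algebra. The same statement over a field $k$ holds if and only if $k$ is algebraic over $\mathbb Q$. Over $\mathbb Q$ we also prescribe Hochschild cochains and chains simultaneously. It follows that every framed $E_2$-algebra over $\mathbb Q$ is the Hochschild cochain complex of a dg algebra with Poincaré duality between its Hochschild cohomology and homology.

## 1. Introduction

### Previous results

Deligne's conjecture says that the Hochschild cochains of an associative algebra form an algebra over the little discs operad $E_2$. It is a theorem [KS1, MS], also for ring spectra [HA, §5.3]. Hochschild cochains and chains together form a *noncommutative calculus* [TT, KS2].

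Kaufmann [Kau] proved a cyclic version: for a symmetric Frobenius algebra, the $E_2$-action extends to the framed little discs. Other versions are in [TZ, Cos, KS2, War]. The most general one is due to Brav and Rozenblyum [BR]. Their construction uses a circle-invariant class that identifies Hochschild cochains with Hochschild chains, or with their dual.

These theorems leave open whether this is *all* the structure there is. Which $E_2$-algebras, calculi and framed $E_2$-algebras actually occur?

Batanin and Markl [BM] showed that the natural multilinear operations on Hochschild cochains form an $E_2$-operad, but this does not determine which algebras occur. Realization is known for special families, such as cochains on a space [GS], polyvector fields on a smooth variety, and the loop homology of a simply connected closed manifold [CJ]. For localizing invariants there is a general result: Ramzi, Sosnilo and Winges [RSW] proved that every spectrum is a $K$-theory spectrum and that every noncommutative motive is the motive of a category. Hochschild cohomology is not a localizing invariant. I know of no earlier general realization theorem for it, even at the level of graded rings.

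### New results

For a ring spectrum $A$, let $Z(A)=\operatorname{hom}_{A\otimes A^{op}}(A,A)$ be its $E_2$-center, or topological Hochschild cohomology. For an algebra over a commutative ring $k$, let $Z_k(A)$ be the $k$-linear version. Over a field, $Z_k(A)$ is the usual Hochschild cochain complex, with cohomology $HH^*(A/k)$. For $\mathbb Q$-algebras, $Z(A)=Z_{\mathbb Q}(A)$. A spectrum is *coconnective* if $\pi_n=H^{-n}$ vanishes for $n>0$.

**Theorem A.** *Every $E_2$-ring is equivalent, as an $E_2$-ring, to $Z(A)$ for some ring spectrum $A$.*

**Theorem B.** *An $E_2$-ring is equivalent to $Z(R)$ for an ordinary associative unital ring $R$ if and only if it is coconnective.*

Over a field, the answer depends on the field.

**Theorem C.** *For a field $k$ the following are equivalent.*

1. *$k$ is an algebraic extension of $\mathbb Q$.*
2. *Every $E_2$-algebra over $k$ is equivalent to $Z_k(A)$ for a dg $k$-algebra $A$.*
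3. *Every coconnective $E_2$-algebra over $k$ is equivalent to $Z_k(A)$ for an ordinary $k$-algebra $A$.*
4. *Every non-negatively graded unital Gerstenhaber algebra over $k$ is isomorphic to $HH^*(A/k)$ for an ordinary $k$-algebra $A$.*
5. *Every finite-dimensional commutative $k$-algebra, placed in degree $0$, is isomorphic to the graded algebra $HH^*(A/k)$ for a dg $k$-algebra $A$.*

For example, every Lie algebra over $\mathbb Q$ is $HH^1$ of an associative algebra with $HH^0=\mathbb Q$ and $HH^{\ge2}=0$. Over $\mathbb C$ or $\mathbb F_p$, however, Hochschild cochains satisfy constraints that the little discs do not see. Proposition 5.1 characterizes the realizable $E_2$-algebras over any commutative base.

Now work over $\mathbb Q$, and write $\mathrm{HH}(A)$ for Hochschild chains with their circle action. If $B$ is an $E_2$-algebra, then $\mathrm{HH}(B)$ is an $S^1$-equivariant algebra. Following [BR], a *calculus* is a pair $(B,M)$, where $M$ is an $S^1$-equivariant $\mathrm{HH}(B)$-module. A dg algebra $A$ has the calculus $(Z(A),\mathrm{HH}(A))$.

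**Theorem D.** *Every calculus over $\mathbb Q$ is equivalent to the calculus of a dg algebra.*

**Corollary E (cyclic converse).** *Let $B$ be a framed $E_2$-algebra over $\mathbb Q$.*

*(a) For each $d\in\mathbb Z$ there are a dg algebra $A$ and a class $\theta\in HC^-_d(A)$ such that $-\cap\theta\colon Z(A)\to\Sigma^{-d}\mathrm{HH}(A)$ is an equivalence and the resulting framed $E_2$-algebra $Z(A)$ is equivalent to $B$.*

*(b) Suppose each $H^n(B)$ is finite-dimensional. Then there are a dg algebra $A$ and an $S^1$-invariant trace $\theta\colon\mathrm{HH}(A)\to\mathbb Q$ such that $z\mapsto\theta(z\cap-)$ is an equivalence $Z(A)\to\mathrm{HH}(A)^*$ and the resulting framed $E_2$-algebra is equivalent to $B$.*

*In particular, every unital BV algebra over $\mathbb Q$ is the Hochschild cohomology of a dg algebra, with BV operator induced by Connes' operator.*

The duality in (b) is the one used in [Kau].

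The algebras we construct are large, and we do not claim that they are smooth or proper. Properness cannot be achieved in general. For proper $A$, the space $HH^n(A)$ is dual to $HH_n(A;A^*)$, so it never has countably infinite dimension.

### The idea

The center of a stable $\infty$-category depends only on its underlying non-additive $\infty$-category; compare the description of Mac Lane cohomology in [JP]. That $\infty$-category is a localization of a contractible poset. The linearization of a contractible poset has only scalar natural endomorphisms, as in [GS]. So if we glue the linearized poset onto the category, only scalars extend to the center of the larger category. Repeating this countably many times leaves only the scalars.

## 2. Preliminaries

We write $\operatorname{hom}$ for mapping spectra and $[x,y]=\pi_0\operatorname{hom}(x,y)$. For functors $G,H$ from a small $\infty$-category $K$ to a stable one, $\operatorname{nat}(G,H)$ is the mapping spectrum in the $\infty$-category of *all* functors. It is a limit over the twisted arrow category [GHN, §5]:
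$$\operatorname{nat}(G,H)\simeq\lim_{(p\to q)\in \operatorname{Tw}(K)}\operatorname{hom}(Gp,Hq).\tag{1}$$

Let $\mathrm{Cat}^{\rm perf}$ be the $\infty$-category of small idempotent complete stable $\infty$-categories. For an $E_2$-ring $B$, the category $\operatorname{Perf}(B)$ is an algebra in $\mathrm{Cat}^{\rm perf}$. A *$B$-linear category* is a left module over it. Limits and colimits of $B$-linear categories are computed in $\mathrm{Cat}^{\rm perf}$.

Since $\operatorname{Perf}(B)$ is thickly generated by its unit, any small thick subcategory of $\operatorname{Ind}(C)$ is $B$-linear whenever $C$ is. Inclusions between such subcategories are $B$-linear.

The center $Z(C)$ is the $E_2$-ring of endomorphisms of the identity among colimit-preserving endofunctors of $\operatorname{Ind}(C)$. We use three standard facts; see [HA, §4.8.5] and [BR, §2.1].

* $B$-linear structures on $C$ are the same as $E_2$-maps $B\to Z(C)$. The same holds relative to a commutative base $k$.
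* $Z(\operatorname{Perf}A)=Z(A)$.
* The underlying spectrum of $Z(C)$ is $\operatorname{nat}(\mathrm{id}_C,\mathrm{id}_C)$, because exact functors form a *full* subcategory of all functors.

The last fact fails for $Z_k$ in general.

For $G\colon K\to C$, whiskering gives a map $Z(C)\to\operatorname{nat}(G,G)$, written $z\mapsto z_G$. If $C$ is $B$-linear, we obtain $\alpha_G\colon B\to\operatorname{nat}(G,G)$. These maps are compatible with precomposition, and with postcomposition by $B$-linear functors. In particular, a fully faithful $B$-linear functor $j\colon C\to D$ gives a *restriction map*
$$Z(D)\to\operatorname{nat}(j,j)\simeq Z(C)$$
of spectra under $B$.

Call a $B$-linear category $C$ *central* if the $E_2$-map $B\to Z(C)$ is an equivalence. This can be checked on underlying spectra, so we will not need to track multiplicative coherences.

The first lemma is a form of results in [Ke2, LV].

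**Lemma 2.1.** *Let $C\subset D$ be a thick subcategory. Suppose one of the restricted Yoneda functors $D\to\operatorname{Fun}^{ex}(C^{op},\mathrm{Sp})$ and $D^{op}\to\operatorname{Fun}^{ex}(C,\mathrm{Sp})$ is fully faithful. Then $Z(D)\to Z(C)$ is an equivalence.*

*Proof.* In the first case, let $h\colon D\to\operatorname{Ind}(C)$ be the embedding. Each $d\in\operatorname{Ind}(C)$ is the colimit of $C_{/d}$, so $h$ is a left Kan extension of $h|_C$. Hence $\operatorname{nat}(h,h)\simeq\operatorname{nat}(h|_C,h|_C)$. The second case follows by passing to opposite categories. ∎

**Lemma 2.2.** *Every $B$-linear category $C$ is a thick $B$-linear subcategory of a category $C^\flat$ such that:*

* *$C^\flat\simeq\operatorname{Perf}(A)$ for a ring spectrum $A$;*
* *$Z(C^\flat)\to Z(C)$ is an equivalence;*
* *$C^\flat$ has an exact endofunctor $\sigma$ with $\sigma\simeq\mathrm{id}\oplus\sigma$.*

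*Proof.* Let $G\in\operatorname{Ind}(C)$ be the sum of countably many copies of each object of $C$. Let $C^\flat$ be the thick subcategory generated by $G$. Take $A=\operatorname{End}(G)$ and $\sigma(d)=d^{\oplus\mathbb N}$, and apply Lemma 2.1. ∎

**Gluing.** For a $B$-linear functor $f\colon X\to C$, let
$$\operatorname{Gl}(f)=X\times_C\operatorname{Fun}(\Delta^1,C)$$
be the $B$-linear category of triples $(x,\,c,\,\varphi\colon c\to fx)$. Finite limits and colimits are computed componentwise. The mapping spectrum from $(x,c,\varphi)$ to $(x',c',\varphi')$ is $\operatorname{hom}(x,x')\times_{\operatorname{hom}(c,fx')}\operatorname{hom}(c,c')$.

Define $B$-linear functors
$$i(c)=(0,c,0),\qquad e(x)=(x,fx,\mathrm{id}),\qquad w(x)=(x,0,0).$$
Then
$$\operatorname{hom}\big((x,c,\varphi),ex'\big)=\operatorname{hom}(x,x'),\qquad \operatorname{hom}\big((x,c,\varphi),ic'\big)=\operatorname{hom}(c,c').\tag{2}$$
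So $e$ and $i$ are fully faithful right adjoints of the two projections. There is a fiber sequence
$$w\longrightarrow e\xrightarrow{\ \eta\ } if.\tag{3}$$
The fiber of $(x,c,\varphi)\to ex$ lies in $i(C)$. Hence $e(X)$ and $i(C)$ generate $\operatorname{Gl}(f)$.

## 3. Proof of Theorem A

Fix an $E_2$-ring $B$. A *positive part* of a $B$-linear category $C$ is a full subcategory $C^+$, closed under finite colimits and extensions, such that every object of $C$ has an iterated suspension in $C^+$. For Theorem A one can start with $C^+=C$. The extra generality is needed for Theorem B.

From $(C,C^+)$ we construct a new pair $(C',C'^+)$.

Every small $\infty$-category is a localization of a poset [Ker, Tags 02MD and 02M2]. Choose a poset $P$ and a localization $P\to C^+$, and let $F\colon P\to C$ be the composite with the inclusion. Localizations are essentially surjective and are weak homotopy equivalences. As $C^+$ has a zero object, $P$ is weakly contractible.

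**Lemma 3.1.** *The map $Z(C)\to\operatorname{nat}(F,F)$ is an equivalence.*

*Proof.* The category $C=\bigcup_n\Sigma^{-n}C^+$ is the Spanier–Whitehead category of $C^+$. So restriction identifies exact functors $C\to C$ with functors $C^+\to C$ that preserve finite colimits [SAG, C.1.1.7]. In particular, $\operatorname{Fun}^{ex}(C,C)\to\operatorname{Fun}(C^+,C)$ is fully faithful. So is $\operatorname{Fun}(C^+,C)\to\operatorname{Fun}(P,C)$, by the definition of a localization. ∎

Let $y\colon P\to\operatorname{Fun}(P^{op},\operatorname{Mod}_B)$ be the linearized Yoneda functor. Then $\operatorname{hom}(yp,yq)$ is $B$ if $p\le q$, and is $0$ otherwise. Let $X$ be the thick subcategory generated by the $yp$. Let $X^+$ be their closure under finite colimits, extensions and retracts. The objects having an iterated suspension in $X^+$ form a thick subcategory, so $X^+$ is a positive part of $X$.

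**Lemma 3.2.** *The map $\alpha_y\colon B\to\operatorname{nat}(y,y)$ is an equivalence.*

*Proof.* By (1), $\alpha_y$ is given by a cone over a diagram indexed by $\operatorname{Tw}(P)$. Each leg $B\to\operatorname{hom}(yp,yq)$, for $p\le q$, is an equivalence. The category $\operatorname{Tw}(P)$ is weakly equivalent to $P$, hence weakly contractible. So the cone is a limit cone. ∎

The category $\operatorname{Fun}(P^{op},\operatorname{Mod}_B)$ is the free presentable $\operatorname{Mod}_B$-module on $P$. Hence $F$ extends to a $\operatorname{Mod}_B$-linear functor into $\operatorname{Ind}(C)$. This restricts to a $B$-linear functor $f\colon X\to C$ with $fy\simeq F$. Put
$$C'=\operatorname{Gl}(f),\qquad C'^+=\{(x,c,\varphi): x\in X^+,\ c\in C^+\}.$$
Then $C'^+$ is a positive part of $C'$, and $i(C^+)\subset C'^+$.

**Proposition 3.3.** *The map $\pi_*B\to\pi_*Z(C')$ is injective. The restriction map $r\colon\pi_*Z(C')\to\pi_*Z(C)$ along $i$ takes values in the image of $\pi_*B$.*

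*Proof.* Let $E=ey\colon P\to C'$. Since $e$ is $B$-linear and fully faithful, Lemma 3.2 shows that the composite
$$B\to Z(C')\to\operatorname{nat}(E,E)$$
is an equivalence. This proves the first claim.

Let $z\in\pi_*Z(C')$. After subtracting an element of $\pi_*B$, we may assume $z_E=0$. We show that $r(z)=0$. Naturality of $z$ with respect to $\eta\colon E\to iF$ gives
$$z_{iF}\circ\eta=\eta\circ z_E=0\quad\text{in }\pi_*\operatorname{nat}(E,iF).$$
By (1) and (2), composition with $\eta$ is an equivalence $\operatorname{nat}(iF,iF)\to\operatorname{nat}(E,iF)$. So $z_{iF}=0$. Under $\operatorname{nat}(iF,iF)\simeq\operatorname{nat}(F,F)$, the element $z_{iF}$ corresponds to $r(z)_F$. Lemma 3.1 now gives $r(z)=0$. ∎

Starting from any pair $(C_0,C_0^+)$, define
$$(C_{n+1},C_{n+1}^+)=(C_n',C_n'^+),\qquad C_\infty=\bigcup_nC_n,\qquad C_\infty^+=\bigcup_nC_n^+.$$

**Theorem 3.4.** *The category $C_\infty$ is central. Thus every $B$-linear category embeds, $B$-linearly and fully faithfully, in a central one.*

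*Proof.* We have $\operatorname{Fun}(C_\infty,C_\infty)=\lim_n\operatorname{Fun}(C_n,C_\infty)$. So $Z(C_\infty)=\lim_nZ(C_n)$ as spectra under $B$.

By Proposition 3.3, the tower $(\pi_*Z(C_n))_{n\ge1}$ contains the constant tower $\pi_*B$, and the quotient tower has zero transition maps. Hence its limit is $\pi_*B$ and its $\lim^1$ vanishes. The Milnor sequence finishes the proof. ∎

By Lemma 2.2, $C_\infty^\flat\simeq\operatorname{Perf}(A)$ is also central. So $B\to Z(A)$ is an equivalence of $E_2$-rings, which proves Theorem A.

## 4. Proof of Theorem B

If $R$ is an ordinary ring, then $R$ is a discrete module over the connective ring spectrum $R\otimes R^{op}$. So $Z(R)$ is coconnective.

Conversely, let $B$ be coconnective. Run the construction of §3 from $C_0=0$, and write $(C,C^+)=(C_\infty,C_\infty^+)$. Put
$$\mathcal E=\{a\in C^+:\operatorname{hom}(c,a)\text{ is coconnective for all }c\in C^+\}.$$

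**Lemma 4.1.** *The set $\mathcal E$ thickly generates $C$. Every $c\in C^+$ receives a map from an object of $\mathcal E$ whose fiber lies in $C^+$.*

*Proof.* Consider an object $a=ey(p)\in C_{n+1}^+$ created at the step $C_n\subset C_{n+1}$. We claim that $a\in\mathcal E$.

For $(x,c,\varphi)\in C_{n+1}^+$, formula (2) gives $\operatorname{hom}((x,c,\varphi),a)=\operatorname{hom}(x,yp)$. For $x=yq$ this is $B$ or $0$, hence coconnective. It is therefore coconnective for all $x\in X^+$.

Now let $m>n+1$ and $(x,c,\varphi)\in C_m^+$. Formula (2) gives $\operatorname{hom}((x,c,\varphi),ia)=\operatorname{hom}(c,a)$, with $c\in C_{m-1}^+$. The claim follows by induction on $m$.

These objects $a$ and $C_n$ generate $C_{n+1}$, which proves the first assertion. For the second, write $c\in C_n^+$ as $F(p)$ and use the fiber sequence $wy(p)\to ey(p)\to ic$ from (3). ∎

Let $\mathcal D=\operatorname{Ind}(C)$. Give it the $t$-structure whose connective part is generated by $C^+$ under colimits and extensions [HA, 1.4.4.11]. Then $d\in\mathcal D_{\le0}$ if and only if $\operatorname{hom}(c,d)$ is coconnective for all $c\in C^+$. So $\mathcal D_{\le 0}$ is closed under filtered colimits, and $\bigcap_n\mathcal D_{\le -n}=0$.

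The heart $\mathcal A$ is a Grothendieck abelian category [HA, 1.3.5.23], and it contains $\mathcal E$. The homology functors $H_n\colon\mathcal D\to\mathcal A$ preserve filtered colimits and sums.

Our ring will be the endomorphism ring of an injective object of $\mathcal A$. The use of injectives follows [LV]. The next two lemmas adapt arguments from [SAG, Appendix C].

**Lemma 4.2.** *If $d\in\mathcal D$ and $[a,d]=0$ for all $a\in\mathcal E$, then $H_0d=0$.*

*Proof.* The category $C^+_{/d}$ has finite colimits, so it is filtered. Let $d^+\in\mathcal D_{\ge0}$ be its colimit in $\mathcal D$. We claim that $d^+=\tau_{\ge0}d$.

Let $c\in C^+$. The map $[c,d^+]\to[c,d]$ is clearly surjective. We check that $[\Sigma^{-1}c,d^+]\to[\Sigma^{-1}c,d]$ is injective. An element of the kernel is represented by a map $u\colon\Sigma^{-1}c\to c'$, with $c'\in C^+_{/d}$, whose composite to $d$ is null. Then $c'\to d$ factors through the cofiber of $u$. This cofiber is an extension of $c$ by $c'$, so it lies in $C^+$. Hence $u$ dies in the colimit.

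Thus $[c,\operatorname{cofib}(d^+\to d)]=0$ for all $c\in C^+$. Since $C^+$ is closed under suspension, the cofiber lies in $\mathcal D_{\le-1}$. This proves the claim.

It follows that $H_0d=\operatorname{colim}_{c\to d}H_0c$. By Lemma 4.1, each $c$ receives a map from some $a\in\mathcal E$ that is an epimorphism on $H_0$. Since $[a,d]=0$, every map $H_0c\to H_0d$ in the colimit cone vanishes. Hence $H_0d=0$. ∎

**Lemma 4.3.** *If $I\in\mathcal A$ is injective and $d\in\mathcal A$, then $\operatorname{hom}(d,I)$ is discrete.*

*Proof.* The functor $d\mapsto\operatorname{Hom}_{\mathcal A}(H_0d,I)$ on $\mathcal D$ is cohomological and takes sums to products. By Brown representability it is $[-,J]$ for some $J\in\mathcal D$. It vanishes on $\mathcal D_{\ge1}$, so $J\in\mathcal D_{\le0}$.

For $a\in\mathcal E$ and $n\ne0$ we have $[\Sigma^na,J]=0$. So $H_nJ=0$ for $n\neq0$, by Lemma 4.2. Therefore $\tau_{\le-1}J\in\bigcap_n\mathcal D_{\le-n}=0$, and $J\in\mathcal A$. By Yoneda, $J\cong I$. Thus $[\Sigma^nd,I]=0$ for $d\in\mathcal A$ and $n\neq0$. ∎

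Choose an injective resolution $a\to I_a^\bullet$ of each $a\in\mathcal E$. Let $I$ be the product in $\mathcal A$ of all the $I_a^n$. It is injective, and each $I_a^n$ is a summand of it. By Lemma 4.3,
$$R=\operatorname{hom}(I,I)$$
is an ordinary ring.

Let $\mathcal I\simeq\operatorname{Perf}(R)$ be the thick subcategory of $\mathcal D$ generated by $I$. Let $D$ be the one generated by $\mathcal E$ and $I$. We have $B$-linear inclusions $C\subset D\supset\mathcal I$. By Theorem 3.4 and Lemma 2.1, $D$ is central. It remains to show that $Z(D)\to Z(\mathcal I)$ is an equivalence.

By the second case of Lemma 2.1, it suffices to show that $h=\operatorname{hom}(-,I)$, with values in left $R$-modules, is fully faithful on $D^{op}$. For $d,d'\in\mathcal D$ put
$$\Phi(d,d')=\operatorname{fib}\big(\operatorname{hom}(d,d')\to\operatorname{hom}_R(hd',hd)\big).$$
This is exact in each variable, and it vanishes for $d'\in\mathcal I$. So it suffices to prove $\Phi(d,a)=0$ for $d\in\mathcal A$ and $a\in\mathcal E$.

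If $d,d'\in\mathcal A$, then $hd$ and $hd'$ are discrete $R$-modules by Lemma 4.3. Both terms defining $\Phi(d,d')$ are then coconnective, and so is $\Phi(d,d')$.

Let $N^n=\ker(I_a^n\to I_a^{n+1})$, so that $N^0=a$. The fiber sequences $N^n\to I^n_a\to N^{n+1}$ give
$$\Phi(d,a)\simeq\Sigma^{-n}\Phi(d,N^n)\quad\text{for all }n\ge0.$$
The right side has no homotopy above degree $-n$. Hence $\Phi(d,a)=0$. So $\mathcal I$ is central, and $B\simeq Z(R)$. ∎

## 5. Dependence on the base

### 5.1. The general answer

Let $k$ be a commutative ring spectrum and $g\colon k\to B'$ a map of $E_2$-rings. By the *centralizer* of $g$ we mean an $E_2$-$k$-algebra representing the following functor: an $E_2$-$k$-algebra $R$ is sent to the space of $E_2$-ring maps $R\to B'$ under $k$.

**Proposition 5.1.** *An $E_2$-$k$-algebra is of the form $Z_k(A)$ if and only if it is the centralizer of some map of $E_2$-rings $k\to B'$.*

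*Proof.* Let $A$ be a $k$-algebra. Maps $R\to Z_k(A)$ of $E_2$-$k$-algebras classify $\operatorname{Mod}_R$-module structures on $\operatorname{Mod}_A$ within $k$-linear categories. A $\operatorname{Mod}_R$-module in $k$-linear categories is the same as a $\operatorname{Mod}_R$-module in presentable stable categories; its $k$-linear structure is recovered by restriction along $k\to R$. So these maps are the $E_2$-maps $R\to Z(A)$ under $k$. Thus $Z_k(A)$ is the centralizer of $k\to Z(A)$.

Conversely, given $g\colon k\to B'$, write $B'\simeq Z(A)$ by Theorem A. Then $g$ makes $\operatorname{Mod}_A$ a $k$-linear category. So $A$, the endomorphism ring of its compact generator, becomes a $k$-algebra. By the first paragraph, $Z_k(A)$ is the centralizer of $g$. ∎

### 5.2. Theorem C: (1) implies (2), (3) and (4)

Let $k$ be algebraic over $\mathbb Q$. The multiplication $k\otimes_{\mathbb Q}k\to k$ is a filtered colimit of projections onto direct factors, so it is a flat epimorphism. Hence, for a dg $k$-algebra $A$, the $k$-linear derived category of bimodules embeds fully faithfully in the $\mathbb Q$-linear one. So $Z_k(A)\to Z(A)$ is an equivalence.

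Given an $E_2$-$k$-algebra $B$, apply the proof of Proposition 5.1 to the unit $k\to B$. The identity of $B$ gives a map of $E_2$-$k$-algebras $B\to Z_k(A)$ whose composite to $Z(A)$ is an equivalence. This proves (2). If $B$ is coconnective, Theorem B lets us take $A$ discrete, which proves (3).

The unital operad $E_2$ is formal over $\mathbb Q$ [Tam, Fre]. So every unital Gerstenhaber algebra over $k$ is the cohomology of an $E_2$-algebra. The $E_2$-structure on the center of an ordinary algebra induces the classical cup product and Gerstenhaber bracket [Far]. Hence (3) gives (4).

Over any field, each of (2), (3) and (4) implies (5). It remains to disprove (5) when $k$ is not algebraic over $\mathbb Q$.

For a dg $k$-algebra $A$, let $K$ be its Hochschild cochain complex, with the brace operations [Get, GV]. The differential and product of $A$ form an element $m\in K^2$ with $m\{m\}=0$. The differential of $K$ is $\delta=[m,-]$, and the cup product is $\pm m\{-,-\}$. In each of the next two subsections we specify a commutative algebra $S$, assume that $H^*(K)\cong S$ is concentrated in degree $0$, and reach a contradiction.

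### 5.3. Characteristic zero with a transcendental element

Let $t\in k$ be transcendental over $\mathbb Q$. Choose a derivation $\partial$ of $k$ with $\partial t=1$. Put
$$q=x^4+tx^2y^2+y^4,\qquad S=k[x,y]/\big((q)+(x,y)^5\big).$$

We first show that $\partial$ extends to a derivation of $S$. Apply $\partial$ to coordinates in a homogeneous basis of $A$. This gives an additive map $\nabla\colon A\to A$ with $\nabla(\lambda a)=\partial(\lambda)a+\lambda\nabla a$.

Regard $K$ as a brace subalgebra of the Hochschild complex of $A$ over $\mathbb Q$. If $f$ is $k$-multilinear, then so is $[\nabla,f]$. Moreover $[\nabla,\lambda f]=\partial(\lambda)f+\lambda[\nabla,f]$.

Thus $[\nabla,m]$ is a $2$-cocycle of $K$, the Kodaira–Spencer cocycle. Since $H^2(K)=0$, there is $h\in K^1$ with $[\nabla-h,m]=0$. The operator $[\nabla-h,-]$ preserves $K$ and commutes with $\delta$. It is a derivation of the cup product up to the standard homotopy $\pm(\nabla-h)\{f,g\}=\mp h\{f,g\}$, which lies in $K$. So it induces a derivation $D$ of $S$ extending $\partial$.

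In characteristic zero, $D$ preserves the nilradical $(x,y)$. Applying $D$ to the relation $q=0$ gives
$$x^2y^2+q_x\,Dx+q_y\,Dy=0\quad\text{in }S.$$
Since $4q=xq_x+yq_y$, the quartic form $x^2y^2$ must lie in the span of $xq_x,\ yq_x,\ xq_y,\ yq_y$. But the linear functional
$$x^2y^2\mapsto1,\qquad x^4,\,y^4\mapsto-t/2,\qquad x^3y,\,xy^3\mapsto0$$
kills these four forms. This is a contradiction.

### 5.4. Characteristic $p$

We use a version of Koblitz's example [BO, §3]:
$$S=k[x_1,\dots,x_6]/(x_1^p,\dots,x_6^p,\ x_1x_2+x_3x_4-x_5x_6).$$

We first show that $S$ lifts modulo $p^2$. Let $W$ be a Cohen ring of $k$ reduced modulo $p^2$. Lift the graded vector space $A$ to a graded free $W$-module, and let $\tilde K$ be its brace algebra of $W$-multilinear cochains. There is an exact sequence
$$0\to K\xrightarrow{p}\tilde K\to K\to0.$$

Lift $m$ to $\tilde m$, and write $\tilde m\{\tilde m\}=p\,o$ with $o\in K^3$. The identity $[\tilde m,\tilde m\{\tilde m\}]=0$ gives $\delta o=0$. Since $H^3(K)=0$, we have $o=\delta h$ for some $h\in K^2$. Replacing $\tilde m$ by $\tilde m-ph$, we get $\tilde m\{\tilde m\}=0$.

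By the brace identities, $[\tilde m,-]$ is now a differential on $\tilde K$, and $\pm\tilde m\{-,-\}$ induces an associative, graded commutative product on cohomology. These identities remain valid if $\tilde m$ has a component of arity zero. Since $H^{\pm1}(K)=0$, the commutative ring $\tilde S=H^0(\tilde K)$ fits into an exact sequence
$$0\to S\xrightarrow{p}\tilde S\to S\to0.$$

Lift each $x_j$ to $\tilde x_j\in\tilde S$. Put $a=\tilde x_1\tilde x_2$, $b=\tilde x_3\tilde x_4$ and $c=\tilde x_5\tilde x_6$. Since $\tilde x_j^p\in p\tilde S$, we have $a^p=b^p=c^p=0$. Since $a+b\equiv c \pmod p$, we also have $(a+b)^p=c^p=0$. Expanding and dividing by $p$ gives
$$\sum_{0<j<p}\tfrac1p\tbinom pj\,a^jb^{p-j}=0\quad\text{in }S.$$

Grade $S$ by $\mathbb Z^3$, with $x_{2j-1}$ and $x_{2j}$ in degrees plus and minus the $j$-th basis vector. The degree-zero part is
$$k[a,b,c]/(a^p,b^p,c^p,a+b-c)=k[a,b]/(a^p,b^p).$$
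In this ring the displayed sum is nonzero, because $ab^{p-1}$ has coefficient $1$. This contradiction completes the proof of Theorem C. ∎

## 6. Calculi and the cyclic converse

In this section everything is over $\mathbb Q$. We use the standard properties of the functor $\mathrm{HH}$, with values in complexes with circle action (see [Ke1] and [BR, §2.3]):

* it is symmetric monoidal;
* it preserves filtered colimits;
* it sends a sequence $C\subset D\to D/C$ to a cofiber sequence, and in particular it is additive on functors.

Additivity and Lemma 2.2 give $\mathrm{HH}(C^\flat)=0$.

Fix a calculus $(B,M)$. Let $\mathcal M$ be the stable $\infty$-category of equivariant $\mathrm{HH}(B)$-modules. Then $\mathrm{HH}$ lifts to a functor from $B$-linear categories to $\mathcal M$. The module $\mathrm{HH}(C)$ is obtained from the calculus of $C$ by restriction along $B\to Z(C)$ [BR, §2.3].

So we need a central $B$-linear category that has a single thick generator and whose Hochschild chains are equivalent to $M$ in $\mathcal M$. We first realize $M$ and then correct the center.

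### 6.1. Realizing the module

**Lemma 6.1.** *For a $B$-linear functor $g\colon Y\to C$, there is a $B$-linear functor $C\to\operatorname{Cone}(g)$ that identifies $\mathrm{HH}(\operatorname{Cone}(g))$ with the cofiber of $\mathrm{HH}(g)$ in $\mathcal M$.*

*Proof.* Take the pushout $\operatorname{Cone}(g)=C\sqcup_YY^\flat$. Pushouts of fully faithful functors in $\mathrm{Cat}^{\rm perf}$ are fully faithful [RSW, §2]. So $C$ embeds in $\operatorname{Cone}(g)$ with quotient $Y^\flat/Y$. Therefore $\mathrm{HH}$ preserves this pushout. Finally, $\mathrm{HH}(Y^\flat)=0$. ∎

Let $T=\bigoplus_{r\ge0}T_r$ be a dg algebra with an additional weight grading. Then $\mathrm{HH}(T)=\bigoplus_r\mathrm{HH}(T)_r$, equivariantly. In weight one, each tensor in the cyclic bar construction has exactly one factor from $T_1$. So this part is the free cyclic object on the simplicial Hochschild complex of $T_0$ with coefficients in $T_1$. Hence
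$$\mathrm{HH}(T)_1\simeq\mathbb Q[S^1]\otimes\mathrm{HH}(T_0;T_1),\tag{4}$$
where $\mathbb Q[S^1]=C_*(S^1;\mathbb Q)$.

**Lemma 6.2.** *Let $x\in\pi_n\mathrm{HH}(C)$. There are a weight-graded dg algebra $T$ and an exact functor $f\colon\operatorname{Perf}(T)\to C$ such that $\mathrm{HH}(T)_1$ is the free $\mathbb Q[S^1]$-module on one class $\xi$ of degree $n$, and $f_*\xi=x$.*

*Proof.* Choose a localization $F\colon P\to C$ with $P$ a poset. The restriction functor
$$\operatorname{Fun}^{ex}(C^{op},\operatorname{Mod}_{\mathbb Q})\to\operatorname{Fun}(P^{op},\operatorname{Mod}_{\mathbb Q})$$
is fully faithful. In dg language this says that $C\otimes^L_{\mathbb QP}C\simeq C$. Hence $\mathrm{HH}(\mathbb QP;C)\to\mathrm{HH}(C)$ is an equivalence.

A Hochschild cycle involves finitely many objects, so $x$ comes from a finite subposet of $P$. Adjoin a greatest element to this subposet, and send it to $0\in C$. Call the resulting finite poset $P_1$, and let $\Lambda$ be its incidence algebra. Put $A=\operatorname{End}(\bigoplus_{p\in P_1}Fp)$. We obtain an algebra map $\Lambda\to A$, and $x$ is the image of some $x'\in\pi_n\mathrm{HH}(\Lambda;A)$.

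The algebra $\Lambda$ is perfect over $\Lambda^e=\Lambda\otimes\Lambda^{op}$, because its normalized bar resolution relative to the vertex idempotents is finite. Since $P_1$ is contractible, $\operatorname{RHom}_{\Lambda^e}(\Lambda,\Lambda)\simeq\mathbb Q$, by [GS] or the proof of Lemma 3.2.

Let $\Theta=\operatorname{RHom}_{\Lambda^e}(\Lambda,\Lambda^e)$. Duality for perfect modules gives
$$\mathrm{HH}(\Lambda;N)\simeq\operatorname{RHom}_{\Lambda^e}(\Theta,N),$$
naturally in the bimodule $N$. It also gives $\operatorname{RHom}_{\Lambda^e}(\Theta,\Theta)\simeq\mathbb Q$. So the homology of $\mathrm{HH}(\Lambda;\Sigma^n\Theta)$ is one-dimensional, spanned by the class $\xi$ of the identity. The class $x'$ corresponds to a bimodule map $\Sigma^n\Theta\to A$, and this map sends $\xi$ to $x'$.

Let $T$ be the derived tensor algebra of $\Sigma^n\Theta$ over $\Lambda$, graded by tensor length. (This is a Calabi–Yau completion in the sense of [Ke3].) The bimodule map extends to an algebra map $T\to A$, which induces $f$. Now apply (4). ∎

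A *pair* is a $B$-linear category $C$ together with a map $\phi\colon\mathrm{HH}(C)\to M$ in $\mathcal M$. A map of pairs is a $B$-linear functor together with a homotopy between the maps to $M$. The $\infty$-category of pairs has filtered colimits, because $\mathrm{HH}$ preserves them.

**Lemma 6.3.** *Let $(C,\phi)$ be a pair, and let $x\in\pi_n\mathrm{HH}(C)$ satisfy $\phi(x)=0$. Then there is a map of pairs $(C,\phi)\to(C',\phi')$ that sends $x$ to zero.*

*Proof.* Take $T,f,\xi$ from Lemma 6.2. We cannot simply form $\operatorname{Cone}(f)$, because $\phi$ need not vanish on the weights other than one. We first modify $f$ so that it does.

The polynomials $(u+1)^r-u^r$, for $r\ge1$, form a basis of $\mathbb Q[u]$. Let $\tau\colon\mathbb Q[u]\to\mathbb Q$ be the coefficient of the first basis vector. Then
$$\tau(1)=1,\qquad\tau\big((u+1)^r-u^r\big)=0\quad\text{for all }r\ge0,\ r\neq1.\tag{5}$$

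Equivariant maps from a connective complex to $\mathbb Q$ are the same as linear functionals on $\pi_0$. So $\tau$ defines an equivariant map $\mathrm{HH}(\mathbb Q[u])\to\mathbb Q$. Put $C[u]=C\otimes\operatorname{Perf}(\mathbb Q[u])$. Since $\tau(1)=1$, we have a map of pairs
$$(C,\phi)\to(C[u],\phi\otimes\tau).$$

Let $\rho\colon T\to T\otimes\mathbb Q[t]$ be the algebra map sending $a\in T_r$ to $a\otimes t^r$. For $v\in\mathbb Q[u]$, let $s_v\colon\mathbb Q[t]\to\mathbb Q[u]$ send $t$ to $v$. Let $f_v\colon\operatorname{Perf}(T)\to C[u]$ be the functor $(f\otimes s_v)\circ\rho$. Set
$$g=f_{u+1}\oplus\Sigma f_u.$$
By additivity,
$$\mathrm{HH}(g)=(\mathrm{HH}(f)\otimes\beta)\circ\mathrm{HH}(\rho),\qquad\text{where }\beta=\mathrm{HH}(s_{u+1})-\mathrm{HH}(s_u).$$
The map $\mathrm{HH}(\rho)$ sends $\mathrm{HH}(T)_r$ to the summand $\mathrm{HH}(T)_r\otimes\mathrm{HH}(\mathbb Q[t])_r$.

We claim that $(\phi\otimes\tau)\circ\mathrm{HH}(g)$ is equivariantly null. It suffices to check this in each weight.

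*Weight $r\ne1$.* The complex $\mathrm{HH}(\mathbb Q[t])_r$ is connective, and its $\pi_0$ is spanned by $t^r$. By (5), $\tau\beta$ is equivariantly null on it.

*Weight $1$.* The group $\pi_n(\mathrm{HH}(T)_1\otimes\mathrm{HH}(\mathbb Q[t])_1)$ is spanned by $\xi\otimes t$. Setting $t=1$ is a retraction of $\rho$, so $\rho_*\xi=\xi\otimes t$. Therefore
$$g_*\xi=x\otimes\big((u+1)-u\big)=x\otimes1.$$
This class maps to $\phi(x)=0$. Since $\mathrm{HH}(T)_1$ is free on $\xi$, the claim follows.

Extend $g$ to a $B$-linear functor $\hat g\colon\operatorname{Perf}(B)\otimes\operatorname{Perf}(T)\to C[u]$. Then $\mathrm{HH}(\hat g)$ is the extension of $\mathrm{HH}(g)$ to the free module $\mathrm{HH}(B)\otimes\mathrm{HH}(T)$. So $(\phi\otimes\tau)\circ\mathrm{HH}(\hat g)$ is null in $\mathcal M$.

By Lemma 6.1, $\phi\otimes\tau$ extends to a map $\phi'$ on the Hochschild chains of $C'=\operatorname{Cone}(\hat g)$. The class $x\otimes1=g_*\xi$ vanishes there. ∎

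**Proposition 6.4.** *Every $M\in\mathcal M$ is equivalent to $\mathrm{HH}(C)$ for some $B$-linear category $C$.*

*Proof.* For each homogeneous $\mu\in\pi_*M$, let $T_\mu$ be the free algebra on one generator of weight one and of the same degree as $\mu$. By (4), there is an equivariant map $\mathrm{HH}(T_\mu)\to\mathrm{HH}(T_\mu)_1\to M$ whose image contains $\mu$. So the coproduct of the categories $\operatorname{Perf}(B)\otimes\operatorname{Perf}(T_\mu)$ underlies a pair with $\pi_*\phi$ surjective.

Well-order the homogeneous elements of $\ker\pi_*\phi$. Kill them in turn by Lemma 6.3, taking colimits at limit ordinals. Repeat this whole process countably many times. In the colimit, $\pi_*\phi$ is bijective. ∎

### 6.2. Proof of Theorem D

By Proposition 6.4, choose $C$ with $\mathrm{HH}(C)\simeq\Sigma^{-1}M$. Put $X=C^\flat/C$. It is $B$-linear, it has a single thick generator, and $\mathrm{HH}(X)\simeq M$.

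Apply Theorem 3.4 to $X$, and then apply Lemma 2.2. This gives a fully faithful $B$-linear functor $j\colon X\to D$, where $D$ is central, has a single thick generator, and satisfies $\mathrm{HH}(D)=0$.

Let $G=\operatorname{Gl}(j)$, with projections $p_X$ and $p_D$. It is generated by $e(X)$ and $i(D)$, so $G\simeq\operatorname{Perf}(A)$ for a dg algebra $A$. The $B$-linear functor $p_X$ identifies $G/i(D)$ with $X$. Hence $\mathrm{HH}(G)\simeq M$ in $\mathcal M$.

It remains to show that $G$ is central. There is a fiber sequence of endofunctors
$$wp_X\to\mathrm{id}_G\to ip_D.$$
The adjunctions $p_X\dashv e$ and $p_D\dashv i$ give
$$\operatorname{nat}(\mathrm{id}_G,wp_X)\simeq\operatorname{nat}(e,w),\qquad\operatorname{nat}(\mathrm{id}_G,ip_D)\simeq\operatorname{nat}(i,i)\simeq Z(D).$$
So the fiber of the restriction map $Z(G)\to Z(D)$ is $\operatorname{nat}(e,w)$. Since $j$ is fully faithful,
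$$\operatorname{hom}(ex,wx')=\operatorname{fib}\big(\operatorname{hom}(x,x')\to\operatorname{hom}(jx,jx')\big)=0.$$
By (1), $\operatorname{nat}(e,w)=0$. Thus $G$ is central, and $(Z(A),\mathrm{HH}(A))\simeq(B,M)$. ∎

### 6.3. Proof of Corollary E

Brav and Rozenblyum prove the following [BR, third theorem of the introduction]. A framed $E_2$-algebra is the same as a calculus $(B,M)$ together with a point $\theta\in M^{hS^1}$ such that
$$B\to\mathrm{HH}(B)\xrightarrow{-\cap\theta}M$$
is an equivalence. This is how a duality class produces the framed structure on Hochschild cochains.

(a) Let $(B,M,\theta)$ be the triple of the given framed $E_2$-algebra. By Theorem D, choose $A$ with calculus $(B,\Sigma^dM)$. Then $\theta$ becomes a class in $\pi_d(\mathrm{HH}(A)^{hS^1})=HC_d^-(A)$. The triple $(Z(A),\Sigma^{-d}\mathrm{HH}(A),\theta)$ is equivalent to $(B,M,\theta)$.

(b) Reflecting the plane gives the same description of framed $E_2$-algebras by triples $(B,N,\theta)$, where $N$ is a right module. By Theorem D, choose $A$ with calculus $(B,N^*)$. The cohomology of $N\simeq B$ is finite-dimensional in each degree, so $N\simeq N^{**}\simeq\mathrm{HH}(A)^*$ as equivariant right modules. Then $\theta$ is the required trace.

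Finally, the framed little discs operad is formal over $\mathbb Q$, by the construction of [Sev] applied to a rational associator. So every unital BV algebra over $\mathbb Q$ is the cohomology of a framed $E_2$-algebra, and (a) applies. ∎
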